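\documentclass{amsproc}
\usepackage{amssymb,amsmath,mathrsfs}
\allowdisplaybreaks
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathscr M}\newcommand{\DD}{\mathscr D}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}^2}
\newcommand{\dd}{\mathrm d}\newcommand{\dx}{\mathrm d^{\times}}
\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The $L^4$-norm on the Picard Manifold]{On the $L^4$-norm of Hecke--Maass
Cusp Forms for $\PGL_2(\Z[i])\backslash\mathbb H^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

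\begin{abstract}
We prove that every $L^2$-normalized Hecke--Maass cusp form $\phi$ of spectral
parameter $T$ on the Picard manifold has $L^4$-norm $O(T^{1/6+\eps})$. This saves a
power over Sogge's bound $T^{1/4}$ at the critical exponent in dimension three. The
main step is the mean Lindel\"of bound for $L(1/2,\Sym^2\phi\times u_j)$ over the
spherical forms $u_j$ of spectral parameter up to $3T$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be an $L^2$-normalized Laplace eigenfunction of frequency $T$ on a
three-dimensional manifold. Sogge \cite{Sogge} proved that its $L^4$-norm on a compact
set is $O(T^{1/4})$. The exponent $4$ is critical: on the sphere, both zonal harmonics
and Gaussian beams attain this bound, so any improvement must rule out both kinds of
concentration. In non-positive curvature, Blair and Sogge \cite{BS} gained a power of
$\log T$.

For Hecke--Maass forms, power savings have been sought since the work of Iwaniec and
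Sarnak \cite{IS}. Over $\Q(i)$, Blomer, Harcos, and Mili\'cevi\'c \cite{BHM} proved
$\|\phi\|_\infty\ll T^{5/6+\eps}$, which improves Sogge's $L^q$-bounds for $q>4$. On
compact arithmetic hyperbolic $3$-manifolds, Hou \cite{Hou} obtained power savings for
$2<q<4$, recently sharpened by Qian \cite{Qian} to $\|\phi\|_{10/3}\ll T^{9/50+\eps}$.
All of these savings tend to zero as $q\to4$. More is known for arithmetic surfaces,
where the critical exponent is $6$; see Humphries--Khan \cite{HK}, Ki \cite{Ki}, and
Hou--Huang \cite{HH}.

In this paper we obtain a power saving at the critical exponent on the Picard manifold.
It is unconditional, applies to every Hecke--Maass cusp form, and holds on the whole
manifold, including the cusp.

\subsection{Notation}

Let $\OO=\Z[i]$ and $e[z]=\exp(2\pi i\Re z)$. Let $\dd z$ be the Lebesgue measure on
$\C$ and $\dx z=\dd z/|z|^2$. Sums over $(n)$ run over non-zero ideals, and sums over
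$n\ne0$ over non-zero elements of $\OO$. Put
\[
S(m,n;c)=\sum_{a\bar a\equiv1\ (\mathrm{mod}\ c)}e\Big[\frac{am+\bar an}{c}\Big].
\]
For $s=\sigma+it$ and $p\in\Z$, set
\[
\chi_{s,p}(z)=|z|^{2s}(z/|z|)^p,\qquad
\wt\Phi(s,p)=\int_{\C^\times}\Phi(z)\chi_{s,p}(z)\,\dx z .
\]
For $4\mid p$, let $\zeta(s,p)=\sum_{(n)}\chi_{-s,p}(n)$. We write
$\zeta(s)=\zeta(s,0)$ for the Dedekind zeta function of $\Q(i)$. The Euler operators
$z\,\partial/\partial z$ and $\bar z\,\partial/\partial\bar z$ are denoted by $\theta$
and $\bar\theta$.

The letter $\varpi$ runs over the cuspidal representations of $\PGL_2$ over $\Q(i)$ that
are unramified at all finite places, and $\lambda_\varpi(n)$ are their Hecke
eigenvalues. The Picard group has no exceptional spectrum \cite{EGM}, so
$\varpi_\infty$ is induced from $(\chi_{i\kappa/2,p},\chi_{i\kappa/2,p}^{-1})$ for some
$(\kappa,p)=(\kappa_\varpi,p_\varpi)\in\R\times\Z$. Those with $p_\varpi=0$ correspond
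to an orthonormal basis $\{u_j\}$ of real Hecke--Maass cusp forms on
$\PGL_2(\OO)\backslash\mathbb H^3$, with Laplace eigenvalues $1+t_j^2$, $t_j\geq0$.

Throughout, $\phi$ is one of the $u_j$, with eigenvalue $1+T^2$, and we may assume that
$T$ is large. All $L$-functions are without gamma factors. A quantity is
\emph{negligible} if it is smaller than any fixed negative power of the large parameter.

\subsection{Main Results}

\begin{thm}\label{thm:L4}
For any $\eps>0$ we have $\|\phi\|_4\ll_\eps T^{1/6+\eps}$.
\end{thm}

The Watson--Ichino formula expresses $\|\phi\|_4^4$ through the products
$L(1/2,\Sym^2\phi\times u_j)L(1/2,u_j)$. We control the first factor on average.

\begin{thm}\label{thm:first}
Uniformly for $1\leq U\leq3T$,
\[
\sum_{U\leq t_j\leq2U}L(1/2,\Sym^2\phi\times u_j)\ll_\eps T^{2+\eps}\Big(U+\frac TU\Big).
\]
\end{thm}

The terms are non-negative, and for $U\asymp T$ this is the mean Lindel\"of bound
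$T^{3+\eps}$. For the second factor we need the Weyl bound in the spectral aspect. Over
$\Q$ it is due to Ivi\'c \cite{Ivic}. Over $\Q(i)$, subconvexity is known from
\cite{MV}, and the Weyl bound for Archimedean twists of a fixed form from \cite{GLQ}.
Neither gives what we need, so we prove the following auxiliary result along the way.

\begin{prop}\label{prop:Weyl}
For $U\geq1$ we have $\sum_{U\leq t_j\leq U+1}L(1/2,u_j)^3\ll_\eps U^{2+\eps}$. In
particular, $L(1/2,u_j)\ll_\eps(1+t_j)^{2/3+\eps}$.
\end{prop}

\subsection{Application: Bounds for the $L^q$-norms}

Interpolating Theorem \ref{thm:L4} with $\|\phi\|_2=1$ and with the sup-norm bound of
\cite{BHM}, we get a power saving for every $q>2$.

\begin{cor}
We have $\|\phi\|_q\ll_\eps T^{1/3-2/(3q)+\eps}$ for $2\leq q\leq4$, and
$\|\phi\|_q\ll_\eps T^{5/6-8/(3q)+\eps}$ for $4\leq q\leq\infty$.
\end{cor}

Sogge's exponents in these ranges are $1/2-1/q$ and $1-3/q$. At $q=10/3$, for instance,
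$1/5$ is reduced to $2/15$.

\subsection{Discussion of the Method}

Blomer, Khan, and Young \cite{BKY} bounded the $L^4$-norm of holomorphic forms by
combining a first moment with the Weyl bound, and we follow that plan. Both of our
moments are treated by a reciprocity formula of Motohashi type. Such formulae are
developed in \cite{Kwan,HK,GHLN} over $\Q$ and in \cite{Wu,Yang} over number fields.
Their application to $L^4$-norms is due to Humphries and Khan \cite{HK}, and the
arithmetic part of our derivation follows \cite{BK,HK}.

The new work is at the complex place. There are about $U^3$ spherical forms of parameter
$U$, in a full family of size $U^4$, and the dual weight for such a thin family must be
located uniformly in $T$. Starting from Qi's formula \cite{Qi-LS} for the Bessel
integral, we use a braid relation in a Kirillov model to reduce the dual weight to an
elementary integral (Lemma \ref{lem:transform}). When $U$ is much smaller than $T$, we
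also enlarge the spherical family by adding non-spherical representations, a device of
Qi \cite{Qi-LS,Qi-Sym}.

The expected bound is $\|\phi\|_4\ll T^\eps$. We do not reach it, and we do not treat
compact quotients.

\section{Preliminaries on $L$-functions}

The field $\Q(i)$ has no unramified quadratic extension, so $\Sym\phi$ is a self-dual
cuspidal representation of $\PGL_3$ \cite{GJ}. Let $A(m,n)=A(n,m)$ be its Fourier
coefficients. We treat two cases together, and \emph{in Case II the symbol $T$ stands
for $0$}.

\smallskip\noindent
\textbf{Case I.} $\Pi=\Sym\phi$, so that
$L(s,\Pi\times\varpi)=\sum_{(m),(n)}A(m,n)\lambda_\varpi(n)|m^2n|^{-2s}$.

\noindent
\textbf{Case II.} $\Pi=1\boxplus1\boxplus1$, so that
$L(s,\Pi\times\varpi)=L(s,\varpi)^3$ and $A(1,n)=\tau_3(n)$.

\smallskip
For $4\mid p$ put $L(s,p;\Pi)=\sum_{(n)}A(1,n)\chi_{-s,p}(n)$, and let
$L(s,\Pi)=L(s,0;\Pi)$. By Lapid \cite{Lapid} in Case I and Guo \cite{Guo} in Case II,
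\begin{equation}\label{eq:pos}
L(1/2,\Pi\times\varpi)\geq0 .
\end{equation}
We also use the standard estimates at the edge of the critical strip \cite{HL,Li}:
\begin{equation}\label{eq:edge}
L(1,\Sym\varpi)^{\pm1}\ll(1+|\kappa_\varpi|+|p_\varpi|)^\eps,\qquad
\sum_{|n|^2\leq N}\frac{|A(1,n)|^2}{|n|^2}\ll(N+T)^\eps,
\end{equation}
and the convexity bound
\begin{equation}\label{eq:convex}
L(1/2,\Sym\phi\times u_j)\ll(1+t_j)(T+t_j)^{2+\eps}.
\end{equation}

\begin{lem}\label{lem:mean}
Let $1\leq S_1\leq S$, and let $p$ run over the multiples of $4$ with $|p|\leq S$. Then
\begin{align}
\sum_p\int_{-S_1}^{S_1}|\zeta(1/2+it,p)|^2\dd t&\ll S_1S^{1+\eps},\label{eq:m2}\\
\sum_p\int_{-S}^{S}|\zeta(1/2+it,p)|^4\dd t&\ll S^{2+\eps},\label{eq:m4}\\
\sum_p\int_{-S}^{S}|L(1/2+it,p;\Sym\phi)|^2\dd t&\ll S(S+T)^{2+\eps}.\label{eq:m3}
\end{align}
\end{lem}

\begin{proof}
These bounds are standard; for \eqref{eq:m4} see \cite{Sarnak}. Apply the approximate
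functional equation \cite[\S5.2]{IK}, and separate its weight from $(t,p)$ by Mellin
inversion. It remains to bound the mean square of
$\sum_{|n|^2\leq N}a_n\chi_{-it,p}(n)/|n|$. In the three cases $|a_n|$ is at most $1$,
$\tau(n)$, $|A(1,n)|$, and $N$ is $S^{1+\eps}$, $S^{2+\eps}$, $S(S+T)^{2+\eps}$.

For the last two bounds, insert a Gaussian majorant in $(t,p)$ and open the square. This
restricts $n'/n$, up to a rapidly decaying factor, to within $1/S$ of a unit. Given $n$,
there are $O(1+N/S^2)$ such $n'$. Hence the mean square is
$O\big((S^2+N)\sum|a_n/n|^2\big)$, and \eqref{eq:edge} applies.

For \eqref{eq:m2}, fix $t$ and do the same in $p$ alone. Up to a unit, $n$ times the
complex conjugate of $n'$ equals $a+bi$ with $|b|\leq a\leq N$. By the divisor bound,
the sum over $p$ is
\[
\ll S^{1+\eps}\sum_{1\leq a\leq N}\frac1a\sum_{|b|\leq a}\Big(1+\frac{S|b|}a\Big)^{-2}
\ll S^{1+\eps}\Big(\log2N+\frac NS\Big).\qedhere
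\]
\end{proof}

\section{The Kuznetsov and Vorono\"i Formulae over $\Z[i]$}

\subsection{The Kuznetsov Formula}

Let $h(\kappa,p)$ be even, entire in $\kappa$, and rapidly decreasing in $(\kappa,p)$
when $\Im\kappa$ is bounded. For $\rho=r+i\omega\in\C/\pi i\Z$ define
\begin{align}
g(\rho)&=\sum_{p}\int_{\R}h(\kappa,p)(\kappa^2+p^2)e^{2i\kappa r+2ip\omega}\dd\kappa,
\label{eq:g}\\
f(z^2)&=2\int g(\rho)\big(e[2z\cosh\rho]+e[-2z\cosh\rho]\big)\dd\rho .\label{eq:f}
\end{align}
Put $\tau_{s,p}(n)=\sum_{(a)(b)=(n)}\chi_{s,p}(a/b)$.

\begin{lem}\label{lem:Kuz}
There are absolute constants $c_1,c_2,c_3>0$ such that, for $m,n\neq0$,
\begin{multline*}
\sum_\varpi\frac{\lambda_\varpi(m)\lambda_\varpi(n)}{L(1,\Sym\varpi)}
h(\kappa_\varpi,p_\varpi)
+c_1\sum_{4\mid p}\int_\R\frac{\tau_{it,p}(m)\tau_{it,p}(n)}{|\zeta(1+2it,2p)|^2}
h(2t,p)\,\dd t\\
=c_2\,\delta_{(m),(n)}\,g(0)+c_3\sum_{\epsilon\in\{1,i\}}\sum_{c\neq0}
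\frac{S(m,\epsilon n;c)}{|c|^2}f\Big(\frac{\epsilon mn}{c^2}\Big).
\end{multline*}
\end{lem}

This is the formula of Bruggeman and Motohashi \cite[Theorem 10.1]{BM}, in the form given
in \cite[\S3]{Qi-LS}. The expression \eqref{eq:f} for the Bessel integral is from
\cite[\S4]{Qi-LS}, where its derivation uses only the evenness and rapid decay of $h$.

\subsection{The Vorono\"i Formula}

Define
\[
\gamma(s,p)=i^{|p|}\pi^{1-2s}\frac{\Gamma(s+|p|/2)}{\Gamma(1-s+|p|/2)},\qquad
\gamma_\Pi(s,p)=\gamma(s,p)\gamma(s+iT,p)\gamma(s-iT,p).
\]
By Tate's local functional equation, the Fourier transform $\int\Phi(x)e[xy]\dd x$ has
Mellin transform $\gamma(s,p)\wt\Phi(1-s,-p)$. The Hankel transform $\Phi^*$ is defined by
\begin{equation}\label{eq:Hankel}
\wt{\Phi^*}(s,p)=\gamma_\Pi(s,p)\wt\Phi(1-s,-p)\qquad(\sigma>0).
\end{equation}
It is an isometry of $L^2(\dd x)$, since $|\gamma_\Pi|=1$ for $\sigma=1/2$. For fixed
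$\sigma>0$, Stirling's formula gives
\begin{equation}\label{eq:Stirling}
\gamma_\Pi(s,p)\ll_T(1+|t|+|p|)^{6\sigma-3}.
\end{equation}

\begin{lem}\label{lem:Vor}
In Case I, let $m,c\neq0$, $a\bar a\equiv1\ (\mathrm{mod}\ c)$, and
$\Phi\in C_c^\infty(\C^\times)$. Then
\[
\sum_{n\neq0}A(m,n)e\Big[\frac{\bar an}c\Big]\Phi(n)
=\sum_{(d)\mid cm}\frac{|d|^2}{|c^2m|^2}\sum_{n\neq0}A(n,d)S\Big(am,n;\frac{cm}d\Big)
\Phi^*\Big(\frac{d^2n}{c^3m}\Big).
\]
\end{lem}

This is the formula of Ichino and Templier \cite{IT}; see \cite{Qi-Gauss} for its
classical form over $\Z[i]$. We have normalized it by the character $e[z]$, for which
$\OO$ is self-dual.

Let $\|\Phi\|_{R}=\max_{j+l\leq R}\sup_x(|x|+1/|x|)^R|\theta^j\bar\theta^l\Phi(x)|$. By
\eqref{eq:Stirling} and Mellin inversion, for every $C$ there is an $R$ such that
\begin{equation}\label{eq:soft}
\theta^j\bar\theta^l\Phi^*(y)\ll_T\|\Phi\|_R\min\{|y|^{-1/2},|y|^{-C}\}\qquad(j+l\leq C).
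\end{equation}
By truncation, Lemma \ref{lem:Vor} therefore holds whenever $\|\Phi\|_R<\infty$ for a
large $R$.

\section{Analysis of the Bessel Integral and Its Hankel Transform}

We use two elementary tools. The first is the Gaussian integral
\begin{equation}\label{eq:Gauss}
\int_\C e[yz^2+2az]\,\dd z=\frac{e[-a^2/y]}{2|y|}.
\end{equation}
It is understood as the limit after inserting $e^{-\eta|z|^2}$, $\eta\to0$, and the
convergence is bounded uniformly in $a$. The second is the stationary phase bound
\begin{equation}\label{eq:SP}
\int_{\R^d}a(x)e^{i\Lambda\Psi(x)+i\ell(x)}\dd x\ll\Lambda^{-d/2},
\end{equation}
uniformly in the real linear form $\ell$. Here $a$ has fixed compact support, near which
$a$ and the real function $\Psi$ have bounded derivatives and $|\det\Psi''|\gg1$. (Localize,
square, and integrate by parts using $|\nabla\Psi(x+y)-\nabla\Psi(x)|\gg|y|$.)

\subsection{Choice of the Test Function}

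Fix an even function $k(x)=\int k_0(r)e^{2ixr}\dd r$, with $k_0\in C_c^\infty(-1,1)$, such
that $k\geq0$ on $\R$ and $k\geq1$ on $[-1,1]$. Given $\eps$, fix integers $\ell_0$, $w_0$,
$J$, each sufficiently large in terms of $\eps$ and the preceding ones. Let $M_0$ be a
large absolute constant, and assume
\begin{equation}\label{eq:param}
M_0\leq P\leq M\leq U,\qquad\text{with $M=P=M_0$ in Case II}.
\end{equation}
Take
\[
h(\kappa,p)=\Big(k\Big(\frac{\kappa-U}M\Big)+k\Big(\frac{\kappa+U}M\Big)\Big)
k\Big(\frac pP\Big)\prod_{j=0}^J\frac{\kappa^2+j^2}{U^2}.
\]
Then $h\geq0$ on $\R\times\Z$, and $h(\kappa,0)\geq1$ for $U\leq\kappa\leq U+M$. By
\eqref{eq:g} and Poisson summation in $p$,
\begin{equation}\label{eq:gshape}
g(\rho)=\sum_\pm e^{\pm2iUr}g_\pm(\rho),\qquad
\partial_r^a\partial_\omega^bg_\pm\ll U^2M^{1+a}P^{1+b},
\end{equation}
with $g_\pm$ supported in $|r|\leq1/M$, $|\omega|\leq1/P$. All $\rho$-integrals are taken
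over this small rectangle. Note that $\|g\|_1\ll U^2$. Write
\[
f(z^2)=e[2z]V(z)+e[-2z]V(-z),\qquad V(z)=2\int g(\rho)e[4z\sinh^2(\rho/2)]\dd\rho .
\]
Put $\Omega=U^4$ in Case I and $\Omega=U^2$ in Case II.

\begin{lem}\label{lem:f}
For fixed $j,l\geq0$,
\begin{align}
\theta^j\bar\theta^lf(x)&\ll U^2|x|^J&&(|x|\leq1),\label{eq:f0}\\
\theta^j\bar\theta^lV(z)&\ll U^4|z|^{-1}\min\{|z|,U\}^{j+l}&&(|z|\geq1),\label{eq:V}\\
\theta^j\bar\theta^lf(x)&\ll\Omega|x|^{(j+l-1)/2}&&(|x|\geq1).\label{eq:finf}
\end{align}
Moreover, $\wt f(v,0)$ continues holomorphically to $\Re v>-J/2$, and for $\Re v>0$
\begin{equation}\label{eq:fMellin}
\wt f(v,0)=8\gamma(2v,0)\int g(\rho)|2\cosh\rho|^{-4v}\dd\rho .
\end{equation}
In particular, $\wt f(1/2,0)=0$.
\end{lem}

\begin{proof}
The function $f(z^2)$ is smooth and even in $z$, with all derivatives $O(U^2)$. Its Taylor
coefficients of degree at most $2J$ are linear combinations of
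$\int g(\rho)e^{2jr+2ip\omega}\dd\rho$ with $j,p\in\Z$ and $|j|\leq J$. These vanish by
Fourier inversion, because $h(ij,p)=0$. This proves \eqref{eq:f0}, and also $\int g=0$.

For $|z|\leq U$, \eqref{eq:V} follows by differentiating under the integral. For
$|z|\geq U$, substitute $v=2\sinh(\rho/2)$ to get $V(z)=\int g_0(v)e[zv^2]\dd v$. By
\eqref{eq:gshape}, $g_0(v)=\int G_0(\nu)e[2\nu v]\dd\nu$ with
$G_0(\nu)\ll U^2(1+|\nu|/U)^{-C}$ for any $C$. Then \eqref{eq:Gauss} gives
\[
V(z)=\frac1{2|z|}\int G_0(\nu)e[-\nu^2/z]\dd\nu ,
\]
and each Euler derivative costs $1+U^2/|z|\ll U$.

In Case I, \eqref{eq:finf} follows from \eqref{eq:V}. In Case II, differentiate
\eqref{eq:f} and apply \eqref{eq:SP} with $d=2$, $\Lambda=|z|$, and $\ell=\pm2Ur$.

The integral $\wt f(v,0)$ converges for $-J/2<\Re v<1/4$. For $0<\Re v<1/8$, integrate
\eqref{eq:f} over $\arg z$ first. The resulting Mellin integral of the Bessel function
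$J_0$ converges absolutely and gives \eqref{eq:fMellin}. As $\cosh\rho\neq0$ on the
support of $g$, this provides the continuation. Finally, $\gamma(1,0)=0$.
\end{proof}

\subsection{Mean Square Estimates}

Define
\[
f_w(x)=|x|^{-2w}f(x),\qquad F_w(y)=e[-y]f_w^*(y).
\]
Let $w$ lie in a fixed compact subset of $3/8<\Re w<w_0+1$. By Lemma \ref{lem:f}, $f_w$ is
a holomorphic function of $w$ with values in $L^2(\dd x)$, and hence so is $F_w$. For
$|w-w_0|<1$ we have $\|f_w\|_R<\infty$, with $R$ as large as we need.

\begin{lem}\label{lem:L2}
{\rm(i)} For fixed $\sigma$ with $3/8\leq\sigma<\min\{2\Re w,7/6\}$, the function
$|y|^{2\sigma}f_w^*(y)$ lies in $L^2(\dx y)$ and is holomorphic in $w$. Its norm is
$O_T(\Omega)$, locally uniformly in $w$.

{\rm(ii)} For $0\leq\ell\leq\ell_0$,
\[
\Big(\sum_p\int_\R(1+|t|+|p|)^{2\ell}\big|\wt F_w(1/2+it,p)\big|^2\dd t\Big)^{1/2}
\ll U^4(U+T^2)^\ell .
\]
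\end{lem}

\begin{proof}
(i) Split $f_w$ into smooth dyadic pieces supported on $|x|\asymp X$. By \eqref{eq:Hankel},
\eqref{eq:Stirling}, and Plancherel, it suffices to bound the Sobolev norm on $\C^\times$,
of order $\nu=\max\{0,6\sigma-3\}\leq4$, of $|x|^{2-2\sigma}$ times each piece. For
$X\geq1$, \eqref{eq:finf} and interpolation give
$O(\Omega X^{2-2\sigma-2\Re w+(\nu-1)/2})$. The exponent is $\sigma-2\Re w$ if
$\sigma\geq1/2$, and $3/2-2\sigma-2\Re w$ if $\sigma\leq1/2$. Both are negative. The pieces
with $X\leq1$ are summable by \eqref{eq:f0}.

(ii) From \eqref{eq:Hankel} and $\Gamma(s+1)=s\Gamma(s)$ we obtain
\[
\theta(\Phi^*)=-((\theta+1)\Phi)^*,\qquad
y\Phi^*=(i/\pi)^3\big(x^{-1}(\theta^3+T^2\theta)\Phi\big)^* .
\]
Hence $\theta(e[-y]\Phi^*)=e[-y](D\Phi)^*$, where
\[
D=-\theta-1-\pi^{-2}x^{-1}(\theta^3+T^2\theta).
\]
For $|w-w_0|<1$, \eqref{eq:soft} justifies repeating this $\ell$ times. Thus on
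$\sigma=1/2$,
\begin{equation}\label{eq:Dl}
(-s-p/2)^\ell\,\wt F_w(s,p)=\big(e[-y](D^\ell f_w)^*\big)^{\sim}(s,p).
\end{equation}

Let $x=z^2$ with $|z|\geq1$. Conjugating by $e[\pm2z]$ replaces
$\theta=x\,\partial/\partial x$ by $\theta\pm\pi iz$. The terms of order $z$ in $D$ then
cancel, since $\mp\pi iz-\pi^{-2}z^{-2}(\pm\pi iz)^3=0$. What remains is a combination of
\[
1,\quad\theta,\quad z^{-1}\theta^2,\quad z^{-2}\theta^3,\quad T^2z^{-1},\quad T^2z^{-2}\theta,
\]
whose coefficients are fixed polynomials in $1/z$. So \eqref{eq:V} gives
\[
D^\ell f_w(x)\ll U^4(U+T^2)^\ell|x|^{-1/2-2\Re w}\qquad(|x|\geq1).
\]
For $|x|\leq1$, \eqref{eq:f0} gives $D^\ell f_w\ll U^2(1+T^2)^\ell$. Therefore
$D^\ell f_w$ is holomorphic in $w$ with values in $L^2(\dd x)$, and has norm
$O(U^4(U+T^2)^\ell)$. By analytic continuation \eqref{eq:Dl} holds for all our $w$, and
Plancherel completes the proof.
\end{proof}

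By (i), $\wt F_w(s,p)$ converges absolutely and is holomorphic in $(s,w)$ for
$3/8<\sigma<\min\{2\Re w,7/6\}$. For $p=0$ it continues to the left through
\begin{equation}\label{eq:left}
\wt F_w(s,0)=\gamma_\Pi(s,0)\wt f(1-s-w,0)+\int(e[-y]-1)f_w^*(y)|y|^{2s}\dx y .
\end{equation}
Indeed, by (i) with the weights $|y|^{3/4}$ and $|y|^{5/4}$, the last integral converges
and is $O_T(\Omega)$, locally uniformly for $-1/8<\sigma<5/8$.

\subsection{An Exact Formula at the Central Point}

Define
\begin{gather}
K(\cosh^2\eta)=\frac{\cos(4T\Re\eta)}{|\sinh\eta|^2},\qquad
B(\xi)=\int g(\rho)K(\xi\sinh^2\rho)\,\dd\rho,\label{eq:B}\\
I(t,p)=\int_\C B(\xi)\,\chi_{it,p}(1+\xi)\frac{\dd\xi}{|\xi(1+\xi)|}.\label{eq:I}
\end{gather}

\begin{lem}\label{lem:transform}
We have $|\wt F_{1/2}(1/2+it,p)|=4|I(t,p)|$.
\end{lem}

\begin{proof}
Put $m(s,p)=\gamma(1/2+s+iT,p)\gamma(1/2+s-iT,p)$. Define unitary operators on
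$L^2(\dx y)$ by
\begin{gather*}
\mathsf I\Phi(y)=\Phi(1/y),\qquad\mathsf N_a\Phi(y)=e[ay]\Phi(y),\qquad
\mathsf F\Phi(y)=|y|\int\frac{\Phi(x)}{|x|}e[xy]\dd x,\\
\wt{\mathsf W\Phi}(it,p)=m(it,p)\wt\Phi(-it,-p).
\end{gather*}
Since $\wt{\mathsf F\Phi}(it,p)=\gamma(1/2+it,p)\wt\Phi(-it,-p)$, we have
$|y|f_{1/2}^*=\mathsf W\mathsf I\mathsf Ff$. By \eqref{eq:f} and \eqref{eq:Gauss},
\[
\mathsf Ff(y)=2|y|\int f(z^2)e[yz^2]\dd z=4\int g(\rho)e[-\cosh^2\rho/y]\dd\rho .
\]
Consequently
\[
|y|F_{1/2}=4\,\mathsf N_{-1}\mathsf W\mathsf N_{-1}G,\qquad
G(y)=\int g(\rho)e[-y\sinh^2\rho]\dd\rho .
\]

Consider the Kirillov model of the representation of $\PGL_2(\C)$ induced from
$(\chi_{iT,0},\chi_{-iT,0})$. In it,
$\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ acts by $\mathsf N_a$, and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts by $\mathsf W$, by the
local functional equation \cite[\S6]{JL}. Multiplying the matrices gives the braid relation
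\begin{equation}\label{eq:braid}
\mathsf N_{-1}\mathsf W\mathsf N_{-1}=\mathsf W\mathsf N_1\mathsf W .
\end{equation}

We claim that $\mathsf WG=\mathsf FB$. Let
$Q(s,p)=\int g(\rho)\chi_{-s,-p}(\sinh^2\rho)\dd\rho$. In the variable $\sinh\rho$ this is
a Mellin transform of a function in $C_c^\infty(\C)$. So it is holomorphic and rapidly
decreasing in $(t,p)$ for $\sigma<1/2$, and $Q(0,0)=\int g=0$. With a constant depending
on $g$, we have $G(y)\ll\min\{|y|,1/|y|\}$. For $0<\sigma<1/2$, Tate's functional equation
and Fubini give
\[
\wt G(s,p)=(-1)^p\gamma(s,p)Q(s,p),\qquad\wt B(s,p)=\wt K(s,p)Q(s,p).
\]
To compute $\wt K$ we use the complex beta integral \cite[Ch.~2]{GGPS}
\[
\int\chi_{s_1,p_1}(u)\chi_{s_2,p_2}(1+u)\frac{\dd u}{|u(1+u)|^2}
=(-1)^{p_1}\frac{\gamma(s_1,p_1)\gamma(s_2,p_2)}{\gamma(s_1+s_2,p_1+p_2)},
\]
valid when $\Re s_1$, $\Re s_2$, $1-\Re(s_1+s_2)>0$, and the identities
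\[
\gamma(s,p)\gamma(1-s,p)=(-1)^p,\qquad\gamma(2s,2p)=2^{4s-1}\gamma(s,p)\gamma(s+1/2,p).
\]
With $u=e^{2\eta}$ they yield
\[
\wt K(s,p)=2\int|u|^{2iT}\chi_{s,p}\Big(\frac{(1+u)^2}{4u}\Big)\frac{\dd u}{|u||1+u|^2}
=\gamma(s,p)\gamma(s+1/2,p)\,m(-s,p).
\]
Thus $\wt G$ and $\wt B$ extend holomorphically, with rapid decay, to $|\sigma|<1/2$. In
particular $B(\xi)\ll_{g,T}\min\{|\xi|^{1/2},|\xi|^{-1/2}\}$, so $B\in L^2(\dx\xi)$ and
\eqref{eq:I} converges absolutely. Moreover,
$\gamma(1/2-s,p)\wt B(s,p)=m(-s,p)\wt G(s,p)$, which on $\sigma=0$ is the claim.

Finally, $\mathsf N_1\mathsf FB=\mathsf FB_1$, where $B_1(1+\xi)=|1+\xi|B(\xi)/|\xi|$. By
\eqref{eq:braid} we get $|y|F_{1/2}=4\,\mathsf W\mathsf FB_1$. The operator
$\mathsf W\mathsf F$ multiplies Mellin transforms by a unimodular factor, and
$\wt B_1(it,p)=I(t,p)$.
\end{proof}

\section{Spectral Reciprocity}

Define
\begin{align*}
\MM(w)&=\sum_\varpi\frac{L(w,\Pi\times\varpi)}{L(1,\Sym\varpi)}h(\kappa_\varpi,p_\varpi)\\
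&\quad+c_1\sum_{4\mid p}\int_\R
\frac{L(w+it,p;\Pi)L(w-it,-p;\Pi)}{|\zeta(1+2it,2p)|^2}h(2t,p)\dd t,\\
\DD(w)&=\sum_{4\mid p}\int_\R\wt F_w(1/2+it,p)\,L(1/2+it,-p;\Pi)\,
\zeta(2w-1/2-it,p)\,\dd t .
\end{align*}
By \eqref{eq:pos} and the self-duality of $\Pi$, every term of $\MM(1/2)$ is non-negative.

\begin{prop}\label{prop:rec}
Assume \eqref{eq:param}, and put $Z=(U+T^2)^{1+\eps}$. Then
\begin{multline*}
\MM(1/2)\ll U^2MP(U+T)^\eps\\
+\sum_{4\mid p,\ |p|\leq Z}\int_{-Z}^Z
\big|I(t,p)\,L(1/2+it,-p;\Pi)\,\zeta(1/2-it,p)\big|\dd t .
\end{multline*}
\end{prop}

\subsection{The Range of Absolute Convergence}

Let $|w-w_0|<1$. The rearrangements below are justified by Lemma \ref{lem:f} and
\eqref{eq:soft}. We first show that
\begin{equation}\label{eq:arith}
\MM(w)=c_2g(0)L(2w,\Pi)+c_4\sum_{q\neq0}|q|^{-4w}\sum_{n\neq0}A(1,n)F_w(n/q)+R_1(w),
\end{equation}
where $R_1=0$ in Case I, while in Case II
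\[
R_1(w)=c_5\operatorname*{Res}_{s=1}\wt f(s-w,0)\zeta(s)^3\zeta(s+2w-1).
\]
Here and below the $c_j$ are constants depending only on the case.

In Case I, apply Lemma \ref{lem:Kuz} to the pair $(1,n)$, multiply by
$A(m,n)|m^2n|^{-2w}$, and sum. The diagonal gives the first term of \eqref{eq:arith}.
Summing over all $n\neq0$ absorbs the unit $\epsilon$, so the off-diagonal is a constant
multiple of
\[
\sum_{(m)}\sum_{c\neq0}|m|^{-4w}|c|^{-2-4w}\sum_{n\neq0}A(m,n)S(1,n;c)f_w(n/c^2).
\]
Open the Kloosterman sum, apply Lemma \ref{lem:Vor}, and put $q=cm$. We obtain
\[
\sum_{q\neq0}\sum_{(d)\mid q}\frac{|d|^2}{|q|^{2+4w}}\sum_{n\neq0}A(n,d)
f_w^*\Big(\frac{d^2n}q\Big)
\sum_{x\bar x\equiv1\,(\mathrm{mod}\,q/d)}e\Big[\frac{dn\bar x}q\Big]
\sum_{(c)\mid q}S(1+dx,0;c).
\]
The last sum is $|q|^2$ if $q\mid1+dx$ and $0$ otherwise. This forces $d=1$ and
$x\equiv-1$, and \eqref{eq:arith} follows.

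In Case II, write
$\lambda_\varpi(n_1)\lambda_\varpi(n_2)=\sum_{(d)\mid(n_1,n_2)}\lambda_\varpi(n_1n_2/d^2)$
and apply Lemma \ref{lem:Kuz} to $(n_1n_2/d^2,n_3)$. The diagonal is
$c_2g(0)\zeta(2w)^3$. For the off-diagonal, put $q=cd$ and use
\[
|q|^2\sum_{(d)\mid(n_1,n_2,q)}|d|^2S\Big(\frac{n_1n_2}{d^2},n_3;\frac qd\Big)
=\sum_{x\in(\OO/q)^3}e\Big[\frac{n_1x_1+n_2x_2+n_3x_3-x_1x_2x_3}q\Big].
\]
To verify this, sum over $x_1$ and $x_2$ with $(x_3,q)=(d)$ fixed. Denote the right side by
$C(n_1,n_2,n_3;q)$. The off-diagonal is then a constant multiple of
\[
\sum_{q\neq0}|q|^{-4-4w}\sum_{n_1n_2n_3\neq0}C(n_1,n_2,n_3;q)f_w(n_1n_2n_3/q^2).
\]
Mellin inversion of $f_w$ on $\sigma=2$ produces the Dirichlet series
\[
\sum_{x\in(\OO/q)^3}e\Big[-\frac{x_1x_2x_3}q\Big]\prod_{j=1}^3E\Big(s,p;\frac{x_j}q\Big),
\qquad E(s,p;\alpha)=\sum_{n\neq0}e[n\alpha]\chi_{-s,-p}(n).
\]
By Hecke's theory, $E(s,p;\alpha)$ is entire, except for a simple pole at $s=1$ when $p=0$
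and $\alpha\in\OO$. For $\sigma<0$,
\[
E(s,p;\alpha)=\gamma(1-s,p)\sum_{0\neq y\in\alpha+\OO}\chi_{s-1,p}(y).
\]
Shifting to $\sigma=-1$ and using this equation gives the second term of \eqref{eq:arith}.
Only the terms with some $x_j=0$ have a pole at $s=1$, and for them
$e[-x_1x_2x_3/q]=1$. So the polar part is that of
\[
\Big(\sum_{x\in\OO/q}E(s,0;x/q)\Big)^3=\big(4|q|^{2-2s}\zeta(s)\big)^3 .
\]
Summing the residues over $q$ gives $R_1(w)$.

In both cases we now apply Mellin inversion to $F_w$ on $\sigma=2$, sum over $q$ and $n$,
and shift to $\sigma=1/2$. This gives
\begin{equation}\label{eq:rec1}
\MM(w)=c_2g(0)L(2w,\Pi)+c_6\DD(w)+R_1(w)+R_2(w),
\end{equation}
where $R_2=0$ in Case I, while in Case II
\[
R_2(w)=c_7\operatorname*{Res}_{s=1}\wt F_w(s,0)\zeta(s)^3\zeta(2w-s).
\]

\subsection{Analytic Continuation}

We continue \eqref{eq:rec1} to the left in the strip $|\Im w|<1/5$. For $\Re w>3/8$, the
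product of $L$-functions in $\DD(w)$ is $O((1+T+|t|+|p|)^3)$ away from the pole, by
convexity. By Lemma \ref{lem:L2}(ii), $\DD(w)$ is therefore holomorphic there, off the
line $\Re w=3/4$. When $w$ crosses this line, the pole $s=2w-1$ of $\zeta(2w-s)$ crosses
the contour and contributes
\[
R_3(w)=c_8\wt F_w(2w-1,0)L(2w-1,\Pi).
\]
In Case I the function $\MM(w)$ is entire. In Case II, when $w$ crosses $\Re w=1$, the
term $p=0$ of its continuous part contributes
\[
R_4(w)=c_9\operatorname*{Res}_{v=1-w}
\frac{\zeta(w+v)^3\zeta(w-v)^3}{\zeta(1+2v)\zeta(1-2v)}h(-2iv,0).
\]
Put $R_4=0$ in Case I. By Lemmas \ref{lem:f}, \ref{lem:L2}(i), and \eqref{eq:left}, the
$R_j$ are meromorphic in the ranges needed. Hence, for $1/2<\Re w<3/4$,
\begin{equation}\label{eq:rec2}
\MM(w)-c_6\DD(w)=c_2g(0)L(2w,\Pi)+R_1(w)+R_2(w)+R_3(w)+R_4(w).
\end{equation}
Call the left side $\Delta(w)$. It is holomorphic on the disc $|w-1/2|\leq1/10$.

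In Case I, let $w\to1/2$. In \eqref{eq:left} with $s=2w-1$, the simple pole of
$\gamma_\Pi(s,0)$ is cancelled by the zero of $\wt f(2-3w,0)$, so $\wt F_w(2w-1,0)$ stays
bounded. Also $L(0,\Pi)=0$, because the completed $L$-function is entire and has the
factor $\Gamma(s)$. Thus $R_3(w)\to0$, and
\[
\Delta(1/2)=c_2g(0)L(1,\Pi)\ll U^2MPT^\eps .
\]

In Case II, fix a small $\eta>0$. On the chord $\Re w=1/2+\eta$ of the disc, every term on
the right of \eqref{eq:rec2} is $O_\eta(U^2)$:
\begin{itemize}
\item for the diagonal, use $g(0)\ll U^2$;
\item for $R_1$ and $R_2$, use Cauchy's formula on $|s-1|=\eta$, with \eqref{eq:fMellin}
and Lemma \ref{lem:L2}(i);
\item for $R_3$, use \eqref{eq:left} and \eqref{eq:fMellin};
\item for $R_4$, note that $h$ is bounded on bounded sets and $\zeta(s)\neq0$ for
$|s|\leq1/2$.
\end{itemize}
On the whole disc, $\Delta(w)\ll U^{C_0}$ with $C_0$ absolute, by convexity and Lemma
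\ref{lem:L2}(ii) with $\ell=5$. In the part of the disc to the left of the chord, the arc
has harmonic measure $O(\eta)$ at $1/2$. The two-constants theorem gives
$\Delta(1/2)\ll_\eta U^{2+O(\eta)}$.

So $\Delta(1/2)\ll U^2MP(U+T)^\eps$ in both cases. By Cauchy--Schwarz and Lemma
\ref{lem:L2}(ii), the part of $\DD(1/2)$ with $\max\{|t|,|p|\}>Z$ is
$O\big(U^4(U+T^2)^{\ell_0}Z^{4-\ell_0}\big)=O(1)$. Proposition \ref{prop:rec} now follows
from Lemma \ref{lem:transform}.

\section{Analysis of the Dual Weight}

\begin{lem}\label{lem:I1}
In Case I, let $\delta>0$ be small, and suppose that $U\ll T$, $M=UT^{-\delta}$, and
$T^{2\delta}\leq P\leq M$. Put $X=UM/T^2$ and $Y=UP/T^2$. Then for any $C>0$,
\[
I(t,p)\ll T^{2\delta}\,\frac{U^3P}{T^2}\,(1+X|t|+Y|p|)^{-C}+T^{-C}.
\]
\end{lem}

\begin{proof}
Write $\xi=-\lambda^2$ and $\lambda=\lambda_1+i\lambda_2$.

\emph{Large $\lambda$.} Suppose that $|\lambda|\geq T^\delta U/T$. Define
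$g_1(\sinh\rho)=g(\rho)/|\cosh\rho|^2$. This function is supported in a disc of radius
$O(1/P)$, and its derivatives of order $j$ are $O(U^{4+j})$. Substituting
$\sinh\rho=\cosh\eta/i\lambda$ in \eqref{eq:B} gives
\[
B(\xi)=\frac1{2|\xi|}\int_{\C/2\pi i\Z}g_1\Big(\frac{\cosh\eta}{i\lambda}\Big)
\cos(4T\Re\eta)\,\dd\eta .
\]
On the support we have $\cosh(\Re\eta)\ll1+|\lambda|/P$. So each derivative of the first
factor in $\Re\eta$ costs $1+U/|\lambda|+U/P\ll T^{1-\delta}$. Partial integration gives
$B(\xi)\ll T^{-C}|\xi|^{-1}\log(2+|\xi|)$, and this range contributes negligibly to
\eqref{eq:I}.

\emph{Localization of $B$.} Now let $|\lambda|\leq T^\delta U/T$, so that
$\lambda\sinh\rho\ll T^{-\delta}$. Then
\[
B(\xi)=\int g(\rho)\frac{\cos(4T\Psi)}{|1+\lambda^2\sinh^2\rho|}\dd\rho,\qquad
\Psi=\Re\operatorname{arcsinh}(\lambda\sinh\rho).
\]
We have
$\operatorname{arcsinh}(\lambda\sinh\rho)=\sum_{0\leq j\leq l}c_{jl}\lambda^{2j+1}\rho^{2l+1}$,
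where the $c_{jl}$ are real, grow at most exponentially, and $c_{00}=1$. Expand each term
into monomials $\lambda_1^a(i\lambda_2)^br^c(i\omega)^d$, with $a+b$ and $c+d$ odd. Only
those with $b+d$ even contribute to $\Psi$. For these, either $a,c$ are both odd or $b,d$
are both odd. Hence
\[
\Psi=\lambda_1r(1+E_1)-\lambda_2\omega(1+E_2),
\]
where $E_1,E_2$ are fixed convergent power series, without constant term, in
$r,\omega,\lambda_jr,\lambda_j\omega$ $(j=1,2)$. Rescale by
\[
r=x/M,\qquad\omega=y/P,\qquad\lambda=(M\alpha+iP\beta)/T,
\]
so that $|x|,|y|\leq1$. The six quantities just listed are $O(T^{-\delta})$, together with
all their derivatives in $x,y,\alpha,\beta$. The same is therefore true of $E_1$ and
$E_2$. By \eqref{eq:gshape}, $B(\xi)$ is a sum of four integrals
\[
U^2\iint a(x,y,\alpha,\beta)
\exp\Big(\pm2iT^\delta x\pm4i\big(\alpha x(1+E_1)-\beta y(1+E_2)\big)\Big)\dd x\,\dd y,
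\]
in which $a$ has bounded derivatives.

If $\big|4|\alpha|-2T^\delta\big|+4|\beta|\geq T^\delta$, the phase has gradient
$\gg T^\delta+|\alpha|+|\beta|$ in $(x,y)$, and its higher derivatives are
$O(|\alpha|+|\beta|)$. So $B(\xi)$ is negligible there. We may thus take $\alpha>0$ and
smoothly restrict $B$ to
\begin{equation}\label{eq:region}
T^\delta/8\leq\alpha\leq T^\delta,\qquad|\beta|\leq T^\delta .
\end{equation}
In this region all derivatives of the phase of positive order in $(\alpha,\beta)$ are
bounded, and $|\xi|\asymp U^2/T^2$. Hence $B(\xi)/|\xi|$ and all its derivatives in
$(\alpha,\beta)$ are $O(T^2)$.

\emph{The Mellin transform.} Put $z=z_1+iz_2=1+\xi$. Then
\[
\frac{1-z_1}X=T^{-\delta}\Big(\alpha^2-\frac{P^2}{M^2}\beta^2\Big),\qquad
-\frac{z_2}Y=2T^{-\delta}\alpha\beta .
\]
On \eqref{eq:region}, this change of variables has bounded derivatives and Jacobian
$\asymp1$. Up to a negligible error, therefore,
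\[
I(t,p)=\int b(z)\chi_{it,p}(z)\frac{\dd z}{|z|},\qquad
\partial_1^j\partial_2^lb\ll T^2X^{-j}Y^{-l},
\]
with $b$ supported in the rectangle $z_1-1\ll T^\delta X$, $z_2\ll T^\delta Y$. Note that
$T^\delta Y\leq T^\delta X=U^2/T^2\ll1$.

The operators $X(z_1\partial_1+z_2\partial_2)$ and $Y(z_1\partial_2-z_2\partial_1)$
preserve these bounds for $b$. They multiply $\chi_{it,p}(z)/|z|$ by $X(2it-1)$ and $iYp$
respectively. Partial integration thus gives the factor $(1+X|t|+Y|p|)^{-C}$.

It remains to integrate $1/|z|$ over the rectangle. The result is
$O(T^{2\delta}XY\log T)$, the logarithm being needed only if $U\asymp T$. Since
$T^{2+2\delta}XY=T^\delta U^3P/T^2$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:I2}
In Case II, we have $I(t,p)\ll U^\eps$ uniformly in $t$ and $p$.
\end{lem}

\begin{proof}
Here $K(x)=1/|1-x|$, so
\[
I(t,p)=\iint\frac{g(\rho)\,\chi_{it,p}(1+\xi)}{|\xi(1+\xi)(1-\xi\sinh^2\rho)|}
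\dd\xi\,\dd\rho .
\]
The functions $U^{-2}g_\pm$ in \eqref{eq:gshape} have bounded derivatives. The
$\xi$-integral converges absolutely and is $O(\log(1/|\rho|))$. So the range
$\rho\ll U^{\eps-1}$ contributes $O(U^{3\eps})$. Split the rest smoothly into $O(\log U)$
ranges $|\rho|\asymp H$, with $U^{\eps-1}\ll H\ll1/M_0$. Let $\psi$ be a fixed radial
cutoff, supported in the disc of radius $1/4$ and equal to $1$ near $0$.

For fixed $\xi$, the $j$-th derivative in $r$ of
$(1-\psi(1-\xi\sinh^2\rho))/|1-\xi\sinh^2\rho|$ is $O(H^{-j}(1+|\xi|H^2)^{-1})$. As
$UH\gg U^\eps$, partial integration against $e^{\pm2iUr}$ shows that this part is
negligible.

In the remaining part, put $\xi\sinh^2\rho=1+u^2$ and $\rho=Hz$. The Jacobian cancels the
singularity at $u=0$. We are left with integrals
\[
U^2H^2\iint a(u,z)\exp\big(\pm2iUH\Re z+i\Re(\tau\varphi(u,z))\big)\dd u\,\dd z,
\qquad\tau=2t-ip,
\]
where $a$ has bounded derivatives and is supported in $|u|\leq1/2$, $|z|\asymp1$. Locally,
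and with all derivatives,
\[
\varphi(u,z)=\log\frac{H^2(\cosh^2(Hz)+u^2)}{\sinh^2(Hz)}=\log(1+u^2)-2\log z+O(H^2).
\]
If $|\tau|$ is less than a small multiple of $UH$, the integral is negligible by partial
integration in $\Re z$. Otherwise, note that the complex Hessian determinant of $\varphi$ is
\[
\frac{4(1-u^2)}{z^2(1+u^2)^2}+O(H^2),
\]
which has modulus $\gg1$ as $M_0$ is large. The real Hessian determinant of
$\Re(\tau\varphi/|\tau|)$ is the square of this modulus. So \eqref{eq:SP} with $d=4$ gives
the bound $U^2H^2|\tau|^{-2}\ll1$.
\end{proof}

\section{Proof of Theorem \ref{thm:first} and Proposition \ref{prop:Weyl}}

For Proposition \ref{prop:Weyl}, we may assume $U\geq M_0$. In Case II, Proposition
\ref{prop:rec}, Lemma \ref{lem:I2}, and \eqref{eq:m4} give $\MM(1/2)\ll U^{2+\eps}$. By
positivity we keep only the $u_j$ with $U\leq t_j\leq U+1$, and we remove the weights by
\eqref{eq:edge}.

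For Theorem \ref{thm:first}, fix a small $\delta>0$. If $U\leq T^{3\delta}$, the result
follows from \eqref{eq:convex} and Weyl's law. Otherwise let $M$ and $P$ be as in Lemma
\ref{lem:I1}. In Proposition \ref{prop:rec} we may then restrict to
\[
|t|\leq S_1=\frac{T^\delta}X=\frac{T^{2+2\delta}}{U^2},\qquad
|p|\leq S=\frac{T^\delta}Y=\frac{T^{2+\delta}}{UP},
\]
where $1\leq S_1\leq S$. By Cauchy--Schwarz, \eqref{eq:m2}, and \eqref{eq:m3},
\begin{align*}
\MM(1/2)&\ll T^{O(\delta)}\Big(U^3P+\frac{U^3P}{T^2}(S_1S)^{1/2}S^{1/2}(S+T)\Big)\\
&\ll T^{O(\delta)}\Big(U^3P+T^2U+\frac{T^3}P\Big).
\end{align*}
The last term is the reason for enlarging the spherical family. Choose
\[
P=\min\big\{M,\max\{T^{2\delta},T/U\}\big\}.
\]
Then $\MM(1/2)\ll T^{2+O(\delta)}(U+T/U)$. By \eqref{eq:pos} and \eqref{eq:edge}, the same
bound holds for the sum of $L(1/2,\Sym\phi\times u_j)$ over $U\leq t_j\leq U+M$. Covering
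$[U,2U]$ by $O(T^\delta)$ such intervals proves Theorem \ref{thm:first}.

\section{Proof of Theorem \ref{thm:L4}}

Let $E_t$ be the unitary Eisenstein series with eigenvalue $1+t^2$. By Parseval,
\begin{equation}\label{eq:Parseval}
\|\phi\|_4^4\ll1+\sum_j|\langle\phi^2,u_j\rangle|^2+\int_\R|\langle\phi^2,E_t\rangle|^2\dd t .
\end{equation}
Put
\[
\mathcal G(t)=\frac{\big|\Gamma\big(\frac{1+it}2\big)\big|^4
\prod_\pm\big|\Gamma\big(\frac{1+it}2\pm iT\big)\big|^2}{|\Gamma(1+iT)|^4|\Gamma(1+it)|^2}
\asymp\frac{\exp(-\pi\max\{0,|t|-2T\})}{T^2(1+|t|)} .
\]
The Watson--Ichino formula \cite{Watson,Ichino}, made explicit at the complex place by
Marshall \cite{Marshall} (see also \cite[Theorem 6.1]{CFR}), and Rankin--Selberg unfolding
give
\begin{align*}
|\langle\phi^2,u_j\rangle|^2&\ll\mathcal G(t_j)
\frac{L(1/2,\Sym\phi\times u_j)L(1/2,u_j)}{L(1,\Sym\phi)^2L(1,\Sym u_j)},\\
|\langle\phi^2,E_t\rangle|^2&\ll\mathcal G(t)
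\frac{\big|L\big(\frac{1+it}2,\Sym\phi\big)\zeta\big(\frac{1+it}2\big)\big|^2}
{L(1,\Sym\phi)^2|\zeta(1+it)|^2}.
\end{align*}
The spectral parameters beyond $3T$ contribute negligibly. In the remaining range the
denominators are $\gg T^{-\eps}$. By \eqref{eq:convex} and \eqref{eq:m3}, the parameters up
to $1$ contribute $O(T^\eps)$. We split the rest into ranges $[U,2U]$ with $1\leq U\leq3T$.

For the continuous spectrum, the classical Weyl bound for the two factors of the Dedekind
zeta function gives $\zeta((1+it)/2)\ll U^{1/3+\eps}$. With the term $p=0$ of
\eqref{eq:m3}, each range contributes $O(U^{2/3}T^\eps)$.

For the cuspidal spectrum, it remains to estimate
\[
\Sigma(U)=\frac1{T^2U}\sum_{U\leq t_j\leq2U}L(1/2,\Sym\phi\times u_j)L(1/2,u_j).
\]
If $T^{1/3}\leq U\leq3T$, then \eqref{eq:pos}, Theorem \ref{thm:first}, and Proposition
\ref{prop:Weyl} give
\[
\Sigma(U)\ll T^\eps\big(U^{2/3}+TU^{-4/3}\big)\ll T^{2/3+\eps}.
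\]
If $U\leq T^{1/3}$, then Theorem \ref{thm:first} with \eqref{eq:convex}, and Proposition
\ref{prop:Weyl} with Weyl's law, give
\[
\sum_{U\leq t_j\leq2U}L(1/2,\Sym\phi\times u_j)^2\ll T^{5+\eps},\qquad
\sum_{U\leq t_j\leq2U}L(1/2,u_j)^2\ll U^{3+\eps}.
\]
By Cauchy--Schwarz, $\Sigma(U)\ll T^{1/2+\eps}U^{1/2}\ll T^{2/3+\eps}$.

Summing over the $O(\log T)$ ranges in \eqref{eq:Parseval}, we obtain
$\|\phi\|_4^4\ll T^{2/3+\eps}$, which is Theorem \ref{thm:L4}.

\end{document}
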